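\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[all]{xy}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\SS}{\mathbb{S}}
\renewcommand{\Re}{\mathrm{Re}}
\newcommand{\sst}{\mathrm{sst}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\cell}{\mathrm{cell}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\MZ}{\mathbf{M}\mathbb{Z}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Lmot}{\mathrm{L}_{\mathrm{mot}}}
\newcommand{\Mor}{\mathcal{M}\mathrm{or}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
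\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sing}{Sing}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[Semi-topological and synthetic spectra]{Semi-topological motivic spectra, synthetic spectra, and spaces of polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cellular part of the stable homotopy theory defined by Friedlander--Walker's semi-topological construction is equivalent to the category of even $MU$-synthetic spectra. No completion is involved, and the Friedlander--Mazur $s$-element becomes the deformation parameter $\tau$. For the universal theory, semi-topological stable cohomotopy, we prove the Quillen--Lichtenbaum property in weights at most one on all smooth varieties. In every weight we identify its groups with homotopy groups of spaces of polynomial maps to affine quadrics. As applications, spaces of Laurent polynomial maps realize the synthetic stable stems, and Suslin's conjecture on morphic cohomology is equivalent to an Oka principle for polynomial maps.
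\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Semi-topological cohomology theories of complex varieties are built from spaces of algebraic cycles or vector bundles with their analytic topology. The basic examples are Friedlander--Lawson's morphic cohomology $L^qH^n(X)$ \cite{FL} and Friedlander--Walker's semi-topological $K$-theory \cite{FW:compK}. They lie between the algebraic and the topological theories, and comparing them with the latter is a deep problem. Suslin conjectures that for smooth $X$ the map $L^qH^n(X)\to H^n(X(\C),\Z)$ is bijective for $n\leq q$ and injective for $n=q+1$. By Beilinson \cite{Beilinson}, this implies Grothendieck's standard conjectures. Heller \cite{Heller} extended Friedlander--Walker's construction to a multiplicative functor $E\mapsto E^{\sst}$ on all motivic spectra (see also \cite{KP}), and raised the question of a semi-topological homotopy theory underlying these examples.

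This paper has two aims. The first is to identify the cellular part of such a homotopy theory. The second is to give a geometric description of its universal cohomology theory.

In Section \ref{sec:sst} we observe that $E^{\sst}\simeq\SS^{\sst}\wedge E$, where $\SS$ is the motivic sphere spectrum, and define $\SH^{\sst}(\C)$ to be the category of $\SS^{\sst}$-modules. Its cellular part is generated by the bigraded spheres. It contains the spectra representing morphic cohomology, semi-topological $K$-theory, and semi-topological cobordism. Our main result, Theorem \ref{thm:main}, is a symmetric monoidal equivalence
$$
\SH^{\sst}(\C)^{\cell}\simeq\Syn,
$$
where $\Syn$ is the category of even $MU$-synthetic spectra. This category is defined purely in terms of topology, and it encodes the Adams--Novikov spectral sequence. The Friedlander--Mazur $s$-element lifts uniquely to $\SS^{\sst}$ and corresponds to the synthetic parameter $\tau$. In particular, the coefficients of \emph{semi-topological stable cohomotopy} $\pi^{p,q}_{\sst}(X)=[X_+,\Sigma^{p,q}\SS^{\sst}]$ are the synthetic stable stems,
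$$
\pi^{-n,-q}_{\sst}(\C)\cong\pi^{\syn}_{n,q}.
$$

The closest earlier results are the following. Pstr\k{a}gowski \cite{Pst} and Gheorghe--Isaksen--Krause--Ricka \cite{GIKR} showed that $\SH(\C)^{\cell}$ and $\Syn$ agree after completion at a prime. They do not agree integrally, because the former sees the rational $K$-theory of $\C$. Theorem \ref{thm:main} says that passing from rational to algebraic equivalence removes exactly this discrepancy, and it recovers their theorem on completion. Levine \cite{Levine:AN} identified the spectral sequence of the realized slice tower of $\SS$ with the Adams--Novikov spectral sequence, and Heller \cite{Heller} computed $E_{\sst}^{p,q}(\C)$ for effective $E$ and $q\geq 0$. Our proof combines Heller's computation with Levine's argument and with a method of Burklund--Hahn--Senger \cite{BHS} for recognizing deformations. A different link, a synthetic realization functor on $\SH(\C)$, is due to Haine--Pstr\k{a}gowski \cite{HP}.

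In Section \ref{sec:QL} we turn to an arbitrary smooth variety $X$ of dimension $d$. Friedlander--Haesemeyer--Walker \cite{FHW} conjecture that $K^{\sst}_k(X)\to KU^{-k}(X(\C))$ is bijective for $k\geq d-1$ and injective for $k=d-2$; see \cite{Wei} for a recent discussion. Theorem \ref{thm:QL} proves the corresponding statement for
$$
\pi^{2q-k,q}_{\sst}(X)\to\pi^{2q-k}(X(\C))
$$
when $q\leq 1$ or $q\geq d$. In the remaining weights it shows that the only obstruction lies in rational morphic cohomology. The case of a point in weight zero amounts to Levine's comparison of motivic and classical stable stems \cite{Levine:comp}.

Semi-topological $K$-theory was first defined using spaces $\Mor(X,Y)$ of algebraic maps. Theorem \ref{thm:mor} gives such a description of the universal theory. Let $Q_{2n-1}$ be the affine quadric $\sum_{i=1}^n x_iy_i=1$. For every smooth affine $X$, every $q$, and $n$ sufficiently large,
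$$
\pi_k\Mor(X\times Q_{2n-1},Q_{2n+2q-1})\cong\pi^{2q-k,q}_{\sst}(X).
$$
The proof uses affine representability \cite{AHW} and the Freudenthal theorem of Asok--Bachmann--Hopkins \cite{ABH}. Taking $X$ to be a torus, we find that for $0\leq k<n-d-2$
$$
\pi_k\Mor(\G_m^d\times Q_{2n-1},Q_{2n-1})\cong\bigoplus_{j=0}^d\big(\pi^{\syn}_{k+j,j}\big)^{\oplus\binom{d}{j}}.
$$
Every nonzero synthetic stable stem of nonnegative weight therefore occurs in the homotopy of an explicit space of Laurent polynomials. For the related question of which homotopy classes of maps of spheres have polynomial representatives, see \cite{FH} and the references there.

We do not prove Suslin's conjecture or the conjecture of Friedlander--Haesemeyer--Walker. Corollary \ref{cor:oka} shows that each is equivalent to an Oka principle comparing polynomial and continuous maps to quadrics, and proves that principle for $q\leq 1$ and for $q\geq d$.

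The paper is organized as follows. Section \ref{sec:prelim} collects background on motivic spectra, realization of presheaves, and synthetic spectra. We define $\SH^{\sst}(\C)$ in Section \ref{sec:sst} and identify its cellular part in Section \ref{sec:cell}. Section \ref{sec:QL} treats the cohomotopy of smooth varieties, and Section \ref{sec:mor} contains the applications to polynomial maps.

\textbf{Notation:} We work with $\infty$-categories, and commutative algebras are $E_\infty$-algebras. Varieties are quasi-projective, and $\Sch/\C$ denotes separated $\C$-schemes of finite type. We omit $\Sigma^\infty$ where no confusion results. Mapping spectra are written $\map(-,-)$, and $\Gamma E=\map(\SS,E)$. Topological realization is $\Re:\SH(\C)\to\Sp$, so that $\Re\,S^{p,q}=S^p$. A spectrum is $m$-connective (resp.\ $m$-truncated) if $\pi_k=0$ for $k<m$ (resp.\ $k>m$). A map of spaces is $m$-connective if its fibers are $(m-1)$-connected.

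\section{Preliminaries}\label{sec:prelim}
This section records the known results which we use, together with two lemmas.

\subsection{Motivic spectra}
Write $f_qE\to E$ for the $q$-effective cover and $s_qE$ for the $q$th slice. The functor $f_q$ preserves colimits, and $f_q\Sigma^{a,b}\simeq\Sigma^{a,b}f_{q-b}$.

By resolution of singularities and $cdh$-descent, $X\mapsto X_+$ extends to a symmetric monoidal functor $\Sch/\C\to\SH(\C)$ with $\Re(W_+)=W(\C)_+$; see \cite{V:cdh} and \cite[Sections 4.1, 4.2]{Heller}. Induction on dimension shows that $W_+$ lies in the thick subcategory generated by smooth schemes. It is therefore effective, and it is dualizable \cite{Riou}. We write $DW_+$ for its dual.

\begin{lemma}\label{lem:dual}
If $X$ is a smooth variety of dimension $d$, then $\Sigma^{2d,d}DX_+$ is effective.
\end{lemma}
\begin{proof}
Choose a smooth projective compactification whose boundary is a strict normal crossings divisor. By homotopy purity, $X_+$ is in the thick subcategory generated by the Thom spectra $\Th_Z(N)$, where $Z$ is a closed stratum and $N$ is its normal bundle. By Atiyah duality the dual of $\Th_Z(N)$ is $\Th_Z(-N-T_Z)$, and $-N-T_Z$ has rank $-d$. The Thom spectrum of a virtual bundle of rank zero is effective, by Mayer--Vietoris for a trivializing cover.
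\end{proof}

We have $\Re\,\MGL\simeq MU$ as commutative algebras, $\Re\,\KGL\simeq KU$, and $\Re\,\MZ\simeq H\Z$. We also use the following facts.
\begin{enumerate}
\item[(M1)] Let $I$ be the fiber of $\SS\to\MGL$. Then $I$ is $1$-effective \cite{Spitzweck} and $\Re\,I$ is $1$-connective. The fiber of $\SS\to\Tot_n\MGL^{\wedge\bullet+1}$ is $I^{\wedge n+1}$ \cite[Proposition 2.14]{MNN}.
\item[(M2)] The spectrum $\MGL^{\wedge n+1}$ is a wedge of copies of $\Sigma^{2j,j}\MGL$ with $j\geq 0$. The map $\Re(f_q\MGL^{\wedge n+1})\to MU^{\wedge n+1}$ is the $2q$-connective cover \cite[Lemmas 2.1, 2.2]{Levine:AN}.
\item[(M3)] There are equivalences $s_j\MGL\simeq\Sigma^{2j,j}\MZ\otimes\pi_{2j}MU$ \cite{Hoyois} and $s_j\KGL\simeq\Sigma^{2j,j}\MZ$ \cite{Levine:coniveau}.
\item[(M4)] The unit $\SS_{\Q}\to\MZ_{\Q}$ is an equivalence, and $\KGL_{\Q}\simeq\bigvee_{j\in\Z}\Sigma^{2j,j}\MZ_{\Q}$ \cite{CD}.
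\item[(M5)] For smooth $X$ and $q\geq 0$, realization $H^n(X,\Z/m(q))\to H^n(X(\C),\Z/m)$ is bijective for $n\leq q$ and injective for $n=q+1$. This is the Beilinson--Lichtenbaum theorem \cite{V:BK}.
\end{enumerate}

\subsection{Realization of presheaves}
Let $F$ be a presheaf of spaces or spectra on $\Sch/\C$. Following Friedlander--Walker, for a topological space $T$ we set
$$
F(T)=\colim_{T\to W(\C)}F(W),\qquad\text{and}\qquad |F|=\colim_{\Delta^{op}}F(\Delta^\bullet_{top}).
$$
The first colimit is filtered. The functor $|-|$ preserves colimits and sends the presheaf represented by $W$ to $\Sing W(\C)$. It inverts $\A^1$-equivalences and $cdh$-local equivalences \cite[Proposition 4.4]{Heller}. The next lemma is a variant of \cite[Theorem 2.6]{FW:rat} and \cite[Theorem 3.18]{Blanc}.

\begin{lemma}\label{lem:real}
Let $0\leq m\leq\infty$ and let $f:F\to G$ be a map of presheaves of spaces on $\Sch/\C$. If $f$ is $m$-connective on the Nisnevich stalks of all smooth schemes, then $|f|$ is $m$-connective. A presheaf of spectra which vanishes on all these stalks has trivial realization.
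\end{lemma}
\begin{proof}
The hypothesis says that over a smooth affine scheme, every lifting problem for $f$ against $\partial\Delta^j\to\Delta^j$ with $j\leq m$ can be solved Nisnevich locally. Every scheme has a $cdh$-cover by smooth affine schemes, so $f$ is $cdh$-locally $m$-connective. Since $cdh$-sheaves are hypercomplete \cite{V:cdh}, this settles the case $m=\infty$.

For finite $m$, the small object argument factors $f$ as $F\to F'\to G$. Here $F'$ is obtained by attaching cells along the maps $W\times\partial\Delta^j\to W\times\Delta^j$ with $j>m$, and $F'\to G$ is schemewise $(m-1)$-truncated. The map $F\to F'$ is schemewise $m$-connective, so $F'\to G$ is locally $m$-connective. It is therefore a local equivalence. Finally $|F|\to|F'|$ is $m$-connective, because $|-|$ preserves colimits.

For a presheaf of spectra $F$, write $F\simeq\colim_j\Sigma^{-j}\Sigma^\infty\Omega^\infty\Sigma^jF$ and apply the first statement to $*\to\Omega^\infty\Sigma^jF$.
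\end{proof}

If $F$ is defined only on smooth affine schemes, then $|F|$ denotes the realization of its left Kan extension. By the lemma, restricting a presheaf to smooth affine schemes does not change its realization. The lemma and $\A^1$-invariance remain valid for such presheaves.

\subsection{Synthetic spectra}
Let $\Fil$ be the category of filtered spectra $\cdots\to M^{q+1}\to M^q\to\cdots$ with the Day convolution product. It is the free presentably symmetric monoidal stable category on the symmetric monoidal poset $(\Z,\leq,+)$. The transition maps are denoted $\tau$. The symmetric monoidal functor $\colim:\Fil\to\Sp$ has as right adjoint the constant filtration functor $c$.

The filtered spectra for which every $M^q$ is $2q$-connective form a symmetric monoidal coreflective subcategory. The coreflection $\tau_{\geq 2*}$ is computed levelwise. It is lax symmetric monoidal, as is its counit. For a spectrum $A$, put
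$$
\nu A=\Tot\big(\tau_{\geq 2*}\,c(A\wedge MU^{\wedge\bullet+1})\big).
$$

\begin{definition}
The \emph{synthetic sphere} is the commutative algebra $\SS_{\syn}=\nu S^0$ in $\Fil$. We write $\Syn$ for its category of modules, and $\pi^{\syn}_{n,q}=\pi_n\SS^q_{\syn}$.
\end{definition}

This is the model of \cite{GIKR}, without completion. For its relation with the definition of even synthetic spectra in \cite{Pst}, see \cite{HP}. The graded pieces of $\SS_{\syn}$ are computed by the cobar complex, so there are long exact sequences
\begin{equation}\label{eqn:les}
\cdots\to\pi^{\syn}_{n,q+1}\xrightarrow{\tau}\pi^{\syn}_{n,q}\to\Ext^{2q-n,2q}_{MU_*MU}(MU_*,MU_*)\to\pi^{\syn}_{n-1,q+1}\to\cdots.
\end{equation}
Up to reindexing, this exact couple gives the Adams--Novikov spectral sequence \cite{Levine:AN}. For $q\leq 0$ we have $\pi^{\syn}_{n,q}=\pi_nS^0$. For $q>0$ the groups $\pi^{\syn}_{n,q}$ are finite and vanish when $n<q$, and $\pi^{\syn}_{q,q}=\Z/2$ has a generator mapping to $\eta^q\in\pi_qS^0$. These statements follow from (\ref{eqn:les}), completeness of the filtration, and the standard facts that $\Ext^{a,2q}=0$ for $a>q$ and that $\Ext^{q,2q}=\Z/2$ is generated by $\alpha_1^q$.

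\section{The semi-topological sphere spectrum}\label{sec:sst}
Here we express Heller's construction as extension of scalars and compute its value on a point in every weight.

The diagonal makes each $DW_+$ a commutative algebra, and sifted colimits of commutative algebras are computed on underlying objects. Hence
$$
\SS^{\sst}=\colim_{[n]\in\Delta^{op}}\ \colim_{\Delta^n_{top}\to W(\C)}DW_+
$$
is a commutative algebra in $\SH(\C)$. Heller's spectrum $\mathcal{Q}^{\sst}E$ \cite[Definition 4.7]{Heller} is the same colimit of the function spectra $F(W_+,E)$. As $W_+$ is dualizable, it is equivalent to $E^{\sst}:=\SS^{\sst}\wedge E$.

\begin{definition}
The category $\SH^{\sst}(\C)$ of \emph{semi-topological motivic spectra} is the category of $\SS^{\sst}$-modules in $\SH(\C)$. Its \emph{cellular part} $\SH^{\sst}(\C)^{\cell}$ is the localizing subcategory generated by the $(S^{p,q})^{\sst}$.
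\end{definition}

A map $T\to W(\C)$ gives a map of commutative algebras $\Re\,DW_+\to\map(T_+,S^0)$. Taking colimits yields an augmentation $\Re\,\SS^{\sst}\to S^0$. We obtain a colimit preserving symmetric monoidal functor
$$
\Re^{\sst}:\SH^{\sst}(\C)\to\Sp,\qquad M\mapsto\Re\,M\wedge_{\Re\,\SS^{\sst}}S^0,
$$
with $\Re^{\sst}(E^{\sst})\simeq\Re\,E$. On maps out of the unit it induces the comparison map
$$
\rho_E:\Gamma E^{\sst}\to\Re\,E.
$$

Let $\omega E$ be the presheaf of spectra $W\mapsto\map(W_+,E)$ on $\Sch/\C$. Since $\SS$ is compact and every $W_+$ is effective, we have
\begin{equation}\label{eqn:gamma}
\Gamma E^{\sst}\simeq|\omega E|\simeq\Gamma(f_0E)^{\sst}.
\end{equation}

\begin{theorem}[{Heller \cite[Theorems 4.11(3) and 5.15]{Heller}}]\label{thm:heller}
\mbox{}
\begin{enumerate}
\item For every $E$ and $m\geq 1$, the map $E/m\to E^{\sst}/m$ is an equivalence.
\item For effective $E$, there are isomorphisms $\pi_n\Gamma E^{\sst}\cong\pi_n\Re\,E$.
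\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:coeff}
If $E$ is effective, then $\rho_E$ is an equivalence. For arbitrary $E$ and $q$ there is a natural equivalence
$$
\map(S^{0,q},E^{\sst})\simeq\Re(f_qE),
$$
under which the comparison map becomes $\Re(f_qE)\to\Re\,E$.
\end{proposition}
\begin{proof}
The source and target of $\rho$ preserve colimits, so for the first statement we may take $E=X_+$ with $X$ smooth. Realizing the natural maps $\Hom(W,X)\to\Omega^\infty\map(W_+,X_+)$ gives a map $\Sing X(\C)\to\Omega^\infty\Gamma(X_+)^{\sst}$. Its composite with $\rho$ is the unit $X(\C)\to\Omega^\infty\Sigma^\infty X(\C)_+$. Thus $\rho_{X_+}$ has a section. By Theorem \ref{thm:heller}(2), it induces surjections between isomorphic finitely generated abelian groups, so it is an equivalence.

For the second statement, apply the first one and (\ref{eqn:gamma}) to $\Sigma^{0,-q}E$.
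\end{proof}

\section{Cellular semi-topological spectra}\label{sec:cell}
We first make $\SH^{\sst}(\C)$ into an algebra over $\Fil$. We then identify the filtered endomorphism algebra of its unit.

\subsection{The $s$-element}
Fix an equivalence $\Re\,S^{0,1}\simeq S^0$, that is, an orientation of the unit circle in $\C^\times$. By Proposition \ref{prop:coeff} there is a unique class
$$
s\in\pi^{0,1}_{\sst}(\C)
$$
which realizes to $1$. Its image in $L^1H^0(\C)\cong\Z$ is the Friedlander--Mazur $s$-element of \cite[Proposition 5.6]{FW:rat}. The following argument adapts the construction of deformations in \cite[Appendix C]{BHS}.

\begin{proposition}\label{prop:fil}
There is a colimit preserving symmetric monoidal functor $i^*:\Fil\to\SH^{\sst}(\C)$, together with a symmetric monoidal equivalence $\Re^{\sst}\circ i^*\simeq\colim$. Its right adjoint is given by
$$
(i_*M)^q=\map(S^{0,q},M),
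$$
and the transition maps are multiplication by $s$.
\end{proposition}
\begin{proof}
The fiber of $\Re^{\sst}$ over the unit is a symmetric monoidal category. Its objects are modules $M$ equipped with an equivalence $\Re^{\sst}M\simeq S^0$. The chosen orientation makes $(S^{0,1})^{\sst}$ an invertible object $L$ of this category. Let $\mathcal{Z}$ be the full symmetric monoidal subcategory on the powers $L^q$, $q\in\Z$.

The space of maps $L^q\to L^{q'}$ is the fiber over $1$ of
$$
\Omega^\infty\map(S^{0,q-q'},\SS^{\sst})\to\Omega^\infty S^0.
$$
By Proposition \ref{prop:coeff}, this map is obtained by applying $\Omega^\infty$ to $\Re(f_{q-q'}\SS)\to S^0$. If $q\leq q'$, it is an equivalence, so the fiber is contractible. If $q>q'$, the composite $\Re(f_{q-q'}\SS)\to S^0\to MU$ factors through the $2$-connective spectrum $\Re(f_1\MGL)$, by (M2). The fiber is then empty.

Thus $\mathcal{Z}$ is equivalent to the poset $(\Z,\leq)$. A symmetric monoidal structure on a poset is determined by its effect on objects, so this is an equivalence with $(\Z,\leq,+)$. The universal property of $\Fil$ extends $\mathcal{Z}\to\SH^{\sst}(\C)$ to the required functor $i^*$. By the definition of $\mathcal{Z}$, the composite $\mathcal{Z}\to\Sp$ is the constant symmetric monoidal functor, whose extension is $\colim$. The formula for $i_*$ follows by adjunction, since the unique map $L^0\to L^1$ is $s$.
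\end{proof}

\subsection{The comparison theorem}
Define $\Phi(E)=i_*(E^{\sst})$. This is an exact, lax symmetric monoidal functor $\SH(\C)\to\Fil$. The counit of $i^*\dashv i_*$ gives
$$
\colim\Phi(E)\simeq\Re^{\sst}i^*i_*(E^{\sst})\to\Re\,E,
$$
and hence a lax symmetric monoidal transformation $\Phi\to c\circ\Re$. By Proposition \ref{prop:coeff}, in filtration degree $q$ it is the map $\Re(f_qE)\to\Re\,E$.

\begin{proposition}\label{prop:unit}
There are equivalences $\Phi(\MGL)\simeq\tau_{\geq 2*}\,c(MU)$ and $\Phi(\SS)\simeq\SS_{\syn}$ of commutative algebras in $\Fil$.
\end{proposition}
\begin{proof}
We have maps of cosimplicial commutative algebras
$$
\Phi(\MGL^{\wedge\bullet+1})\leftarrow\tau_{\geq 2*}\Phi(\MGL^{\wedge\bullet+1})\to\tau_{\geq 2*}\,c(MU^{\wedge\bullet+1}).
$$
Both are equivalences by (M2). This proves the first statement and identifies $\Tot\Phi(\MGL^{\wedge\bullet+1})$ with $\SS_{\syn}$.

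It remains to show that the algebra map $\Phi(\SS)\to\Tot\Phi(\MGL^{\wedge\bullet+1})$ is an equivalence. By (M1) and exactness of $\Phi$, its fiber in filtration degree $q$ is
$$
\lim_n\Re(f_qI^{\wedge n+1}).
$$
For $n+1\geq q$ the spectrum $I^{\wedge n+1}$ is $q$-effective. The $n$th term is then $(\Re\,I)^{\wedge n+1}$, which is $(n+1)$-connective. The limit therefore vanishes.
\end{proof}

\begin{theorem}\label{thm:main}
The functor $i_*$ induces a symmetric monoidal equivalence
$$
\SH^{\sst}(\C)^{\cell}\xrightarrow{\ \simeq\ }\Syn.
$$
It carries $s$ to $\tau$ and $\Re^{\sst}$ to $\colim$. For a cellular motivic spectrum $E$, it carries $E^{\sst}$ to a synthetic spectrum whose $q$th term is $\Re(f_qE)$.
\end{theorem}
\begin{proof}
The functor $i^*$ takes values in $\SH^{\sst}(\C)^{\cell}$, and the restriction of $i_*$ is its right adjoint. The objects $(S^{0,q})^{\sst}$ are compact generators of this subcategory, so $i_*$ preserves colimits and is conservative there.

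The projection map $N\otimes i_*M\to i_*(i^*N\wedge_{\SS^{\sst}}M)$ is an equivalence when $N$ is invertible. Invertible objects generate $\Fil$ under colimits, so it is an equivalence for all $N$. These are the three hypotheses of \cite[Proposition 5.29]{MNN}. It follows that $i_*$ induces a symmetric monoidal equivalence onto the category of modules over $i_*\SS^{\sst}=\Phi(\SS)$. By Proposition \ref{prop:unit} this category is $\Syn$.

The natural map $\colim i_*M\to\Re^{\sst}M$ is an equivalence on spheres by Proposition \ref{prop:coeff}, and hence on all cellular $M$. The remaining assertions are contained in Propositions \ref{prop:coeff} and \ref{prop:fil}.
\end{proof}

\begin{corollary}\label{cor:stems}
There is an isomorphism of bigraded rings $\pi^{-n,-q}_{\sst}(\C)\cong\pi^{\syn}_{n,q}$. The cofiber $\SS^{\sst}/s$ is a commutative algebra with coefficients
$$
[S^{n,q},\SS^{\sst}/s]\cong\Ext^{2q-n,2q}_{MU_*MU}(MU_*,MU_*).
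$$
Up to reindexing, the $s$-Bockstein spectral sequence of $\SS^{\sst}$ is the integral Adams--Novikov spectral sequence.
\end{corollary}
\begin{proof}
The cofiber of $\tau$ on the unit of $\Fil$ is a commutative algebra, and $i^*$ sends it to $\SS^{\sst}/s$. The rest follows from the theorem and (\ref{eqn:les}).
\end{proof}

\begin{remark}
By Theorem \ref{thm:heller}(1), extension of scalars identifies the $\ell$-power torsion objects of $\SH(\C)^{\cell}$ with those of $\SH^{\sst}(\C)^{\cell}$. It therefore identifies their $\ell$-completions, and Theorem \ref{thm:main} recovers the equivalence of \cite{Pst, GIKR}. The first part of Proposition \ref{prop:unit} is a multiplicative form of Heller's computation of the coefficients of semi-topological cobordism \cite[Remark 6.2]{Heller}.
\end{remark}

\begin{remark}
The theorem also produces semi-topological theories directly from topology. If $A$ is a connective commutative ring spectrum, such as $\mathit{tmf}$, then $\nu A$ corresponds to a commutative $\SS^{\sst}$-algebra whose realization under $\Re^{\sst}$ is $A$.
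\end{remark}

\section{Semi-topological cohomotopy of smooth varieties}\label{sec:QL}
Throughout this section $X$ is a smooth variety of dimension $d$. For a motivic spectrum $E$, let $C(X,E)$ be the cofiber of the comparison map
$$
\rho_{DX_+\wedge E}:\map(X_+,E^{\sst})\to\map(X(\C)_+,\Re\,E).
$$
The functor $C(X,-)$ preserves colimits. The spectra $\MZ^{\sst}$ and $\KGL^{\sst}$ represent morphic cohomology and semi-topological $K$-theory \cite[Propositions 5.6, 5.7]{Heller}. Hence Suslin's conjecture for $X$ in weight $q$ says that $C(X,\Sigma^{2q,q}\MZ)$ is $(q-1)$-truncated. The semi-topological Quillen--Lichtenbaum conjecture \cite[Conjecture 7.13]{FHW} says that $C(X,\KGL)$ is $(d-2)$-truncated.

The following lemma uses the familiar passage from Beilinson--Lichtenbaum to Quillen--Lichtenbaum, followed by descent along $\SS\to\MGL$.

\begin{lemma}\label{lem:finite}
Let $q\in\Z$ and $m\geq 1$.
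\begin{enumerate}
\item If $E$ is $d$-effective, then $C(X,E)=0$.
\item The spectrum $C(X,\Sigma^{2q,q}\MZ)/m$ is $(q-1)$-truncated.
\item The spectrum $C(X,E)/m$ is $(d-2)$-truncated when $E$ is one of $\Sigma^{2q,q}\MZ$, $\Sigma^{2q,q}\MGL$, $\KGL$, or $S^{2q,q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{(1)} Combine Lemma \ref{lem:dual} and Proposition \ref{prop:coeff}.

\textit{(2)} By Theorem \ref{thm:heller}(1), on $\pi_k$ the comparison map modulo $m$ is
$$
H^{2q-k}(X,\Z/m(q))\to H^{2q-k}(X(\C),\Z/m).
$$
For $q\geq 0$ the claim is (M5). For $q<0$ the source vanishes, and the target vanishes for $k>2q$. This suffices since $2q\leq q-1$.

\textit{(3)} For $\Sigma^{2q,q}\MZ$, use (1) if $q\geq d$ and (2) if $q\leq d-1$. For $E=\Sigma^{2q,q}\MGL$ or $E=f_q\KGL$, part (1) allows us to replace $E$ by $E/f_dE$. This has a finite filtration by slices, so (M3) reduces us to the previous case. Filtered colimits preserve truncated spectra, which gives the claim for $\KGL=\colim_q f_{-q}\KGL$. By (M2) we also obtain it for $\Sigma^{2q,q}\MGL^{\wedge n+1}$.

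Finally choose $n$ with $n+1+q\geq d$. By (M1) and part (1),
$$
C(X,S^{2q,q})\simeq\Tot_nC(X,\Sigma^{2q,q}\MGL^{\wedge\bullet+1}).
$$
A limit of $(d-2)$-truncated spectra is $(d-2)$-truncated.
\end{proof}

We will use the following observation repeatedly. If $C$ is a spectrum such that $C/m$ is $t$-truncated for all $m$, then multiplication by $m$ is bijective on $\pi_kC$ for $k>t$. Consequently
\begin{equation}\label{eqn:rat}
\pi_kC\cong\pi_kC\otimes\Q\qquad\text{for }k>t.
\end{equation}

\begin{theorem}\label{thm:QL}
Let $X$ be a smooth variety of dimension $d$.
\begin{enumerate}
\item For all $q$ and all $k\geq d-1$, the map $\pi_kC(X,S^{2q,q})\to\pi_kC(X,\Sigma^{2q,q}\MZ)$ is an isomorphism of rational vector spaces.
\item If $q\leq 1$, or more generally if Suslin's conjecture holds for $X$ in weight $q$, then
$$
\pi^{2q-k,q}_{\sst}(X)\to\pi^{2q-k}(X(\C))
$$
is bijective for $k\geq d-1$ and injective for $k=d-2$. If $q\geq d$, it is bijective for all $k$.
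\item The map in \textup{(2)} is bijective for $k\geq d-1$ and injective for $k=d-2$ in all weights $q$ if and only if $X$ satisfies the semi-topological Quillen--Lichtenbaum conjecture.
\end{enumerate}
\end{theorem}
\begin{proof}
\textit{(1)} Both groups are rational by Lemma \ref{lem:finite}(3) and (\ref{eqn:rat}). The map is a rational isomorphism by (M4).

\textit{(2)} The case $q\geq d$ is Lemma \ref{lem:finite}(1). If $q\leq d-1$ and Suslin's conjecture holds, then $C(X,\Sigma^{2q,q}\MZ)$ is $(d-2)$-truncated and we apply (1).

Suslin's conjecture is known for $q\leq 1$, for the following reasons. For $q<0$ morphic cohomology vanishes. For $q=0$ it is $H^0(X(\C),\Z)$, concentrated in degree zero. For $q=1$ and $X$ projective it is \cite[Theorem 9.3]{FL}. For general $X$, choose a smooth projective compactification $\overline X$. By purity, the fiber of $C(\overline X,\Sigma^{2,1}\MZ)\to C(X,\Sigma^{2,1}\MZ)$ is a finite extension of spectra $C(Z,\Sigma^{2-2e,1-e}\MZ)$, where $Z$ is a smooth stratum of the boundary of codimension $e\geq 1$. These are $(-1)$-truncated, so $C(X,\Sigma^{2,1}\MZ)$ is $0$-truncated.

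\textit{(3)} By Lemma \ref{lem:finite}(3), (\ref{eqn:rat}), and (M4), for $k\geq d-1$ we have
\[
\pi_kC(X,\KGL)\cong\bigoplus_q\pi_kC(X,S^{2q,q}).\qedhere
\]
\end{proof}

\section{Applications to spaces of polynomial maps}\label{sec:mor}
We now realize semi-topological cohomotopy by spaces of algebraic maps and translate the preceding results into statements about these spaces.

Let $P$ and $Y\subseteq\A^N$ be affine varieties, and exhaust $\mathcal{O}(P)$ by finite dimensional subspaces $V_a$. The maps $P\to Y$ with coordinates in $V_a$ form a closed subscheme $W_a\subseteq V_a^N$. We set
$$
\Mor(P,Y)=\colim_aW_a(\C),
$$
with the colimit of the analytic topologies. The presheaf $\Hom(P\times-,Y)$ is $\colim_aW_a$, and every compact subset of $\Mor(P,Y)$ lies in some $W_a(\C)$. Therefore
\begin{equation}\label{eqn:mor}
|\Hom(P\times-,Y)|\simeq\Mor(P,Y).
\end{equation}

\begin{lemma}\label{lem:loop}
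Let $E$ be a motivic spectrum. Suppose that for $k<0$ the Nisnevich sheaf on smooth schemes associated to $\pi_k\omega E$ is torsion. Then the natural map $|\Omega^\infty\omega E|\to\Omega^\infty\Gamma E^{\sst}$ is an equivalence.
\end{lemma}
\begin{proof}
Let $E'\to E\to E''$ be the cofiber sequence in which $E'$ is the connective cover for the homotopy $t$-structure. For smooth $U$ the spectrum $\omega E''(U)$ is $(-1)$-truncated. Hence $|\Omega^\infty\omega E'|\simeq|\Omega^\infty\omega E|$ by Lemma \ref{lem:real}.

The hypothesis implies that $(f_0E'')_{\Q}=0$. Thus $f_0E''$ is a colimit of the spectra $\Sigma^{-1}f_0E''/m$, and Theorem \ref{thm:heller}(1) gives $f_0E''\simeq(f_0E'')^{\sst}$. By (\ref{eqn:gamma}), $\Gamma(E'')^{\sst}\simeq\Gamma E''$ is $(-1)$-truncated. Hence $\Omega^\infty\Gamma(E')^{\sst}\simeq\Omega^\infty\Gamma E^{\sst}$.

We may therefore assume that $E$ is connective. Let $F$ be the schemewise connective cover of $\omega E$. Lemma \ref{lem:real} shows that $|F|\simeq|\omega E|\simeq\Gamma E^{\sst}$. The result follows because $\Omega^\infty$ commutes with sifted colimits of connective spectra.
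\end{proof}

For a smooth affine variety $X$, write
$$
M_n(X,q)=\Mor(X\times Q_{2n-1},Q_{2n+2q-1}),
$$
and write $M^{top}_n(X,q)$ for the space of all continuous maps between the complex points of these varieties. Recall that $Q_{2n-1}$ is motivically equivalent to $S^{2n-1,n}$.

\begin{theorem}\label{thm:mor}
Let $X$ be a smooth affine variety of dimension $d$ and let $q\in\Z$. Suppose that $n\geq 1$, that $n+q\geq\max(3,d+1)$, and that $b:=n+2q-d-2\geq 0$. There is a commutative square
$$
\xymatrix{
M_n(X,q)\ar[r]\ar[d] & \Omega^\infty\map(X_+,\Sigma^{2q,q}\SS^{\sst})\ar[d]^{\rho}\\
M_n^{top}(X,q)\ar[r] & \Omega^\infty\map(X(\C)_+,S^{2q})
}
$$
whose horizontal maps are $b$-connective. In particular, for $k<b$ and any base point,
$$
\pi_kM_n(X,q)\cong\pi^{2q-k,q}_{\sst}(X).
$$
\end{theorem}
\begin{proof}
Put $r=n+q$, $P=X\times Q_{2n-1}$, and $Y=Q_{2r-1}$. Choose base points on the two quadrics. Stably $P_+\simeq\Sigma^{2n-1,n}X_+\vee X_+$, so $E=\Sigma^{2r-1,r}DP_+$ splits as
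$$
E\simeq E_1\vee E_2,\qquad E_1=\Sigma^{2q,q}DX_+,\quad E_2=\Sigma^{2r-1,r}DX_+.
$$
Stabilization defines a map of presheaves $\Hom(P\times-,Y)\to\Omega^\infty\omega E$, compatible with stabilization of continuous maps. Realizing it and using (\ref{eqn:mor}), we obtain the square in the statement. Its top arrow is the composite
$$
M_n(X,q)\xrightarrow{\alpha}|\Omega^\infty\omega E|\xrightarrow{\beta}\Omega^\infty\Gamma E^{\sst}\xrightarrow{\gamma}\Omega^\infty\Gamma E_1^{\sst}.
$$

\textit{The map $\alpha$ is $b$-connective.}
On smooth affine schemes, let $G(U)=(\Lmot Y)(P\times U)$, where $\Lmot$ is motivic localization. By \cite[Theorem 4.2.1]{AHW}, the map $\Sing^{\A^1}Y\to\Lmot Y$ is an equivalence on smooth affine schemes. So $\Hom(P\times-,Y)\to G$ is an $\A^1$-equivalence, and $M_n(X,q)\simeq|G|$. By Lemma \ref{lem:real} it suffices to show that $G\to\Omega^\infty\omega E$ is $b$-connective on stalks. This map is obtained by evaluating $\Lmot Y\to\Omega^\infty_{\mathbb{P}^1}\Sigma^\infty_{\mathbb{P}^1}Y$ on $P\times-$.

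By \cite[Theorem 1]{ABH}, for $t\geq 3$ the fiber of $S^{2t-1,t}\to\Omega^{2,1}\Sigma^{2,1}S^{2t-1,t}$ is weakly $S^{4t-3,2t}$-cellular. In particular its homotopy sheaves vanish below degree $2t-3$. Take $t=r+j$ and apply $\Omega^{2j,j}$, which lowers connectivity by at most $j$ \cite{Morel}. Passing to the colimit over $j$, we find that the fiber of $\Lmot Y\to\Omega^\infty_{\mathbb{P}^1}\Sigma^\infty_{\mathbb{P}^1}Y$ has homotopy sheaves $\mathcal{A}_i$ only in degrees $i\geq 2r-3$. These sheaves are strictly $\A^1$-invariant \cite{Morel}. Since $r\geq 3$, the source and target are simply connected. Thus each stage $Z_i\to Z_{i-1}$ of the Moore--Postnikov tower is pulled back from $*\to K(\mathcal{A}_i,i+1)$.

Let $\mathcal{A}$ be any strictly $\A^1$-invariant sheaf. The sheaf associated to $U\mapsto H^j(P\times U,\mathcal{A})$ is a homotopy sheaf of an $\A^1$-local sheaf of spectra. It is therefore strictly $\A^1$-invariant, and vanishes if it vanishes on all function fields $K$ \cite{Morel}. Its value on $K$ is
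$$
H^j(X_K,\mathcal{A})\oplus H^{j-n+1}(X_K,\mathcal{A}_{-n}),
$$
where $\mathcal{A}_{-n}$ is the $n$-fold contraction. This is zero for $j>d+n-1$. Consequently $Z_i(P\times-)\to Z_{i-1}(P\times-)$ is $(i-d-n+1)$-connective on stalks. The tower converges uniformly on smooth schemes of bounded dimension, so it also converges on stalks. Hence $G\to\Omega^\infty\omega E$ has connectivity at least $2r-3-d-n+1=b$ on stalks.

\textit{The map $\beta$ is an equivalence.}
We check the hypothesis of Lemma \ref{lem:loop}. As above, it suffices to do so on function fields. By (M4),
$$
\pi_k\omega E(K)\otimes\Q=H^{2q-k}(X_K,\Q(q))\oplus H^{2r-1-k}(X_K,\Q(r)).
$$
Motivic cohomology of a smooth scheme vanishes in degrees above twice the weight. For $k<0$ this leaves only the group $CH^r(X_K)_{\Q}$ in degree $k=-1$, which is zero since $r>d$.

\textit{The remaining maps are $b$-connective.}
As $r\geq d$, Lemma \ref{lem:finite}(1) gives $\Gamma E_2^{\sst}\simeq\map(X(\C)_+,S^{2r-1})$. The space $X(\C)$ has the homotopy type of a complex of dimension at most $d$. So this spectrum is $(2r-1-d)$-connective, and $2r-1-d\geq b$. This treats $\gamma$ and its topological analogue. By the classical Freudenthal theorem, $M_n^{top}(X,q)\to\Omega^\infty\Re\,E$ has connectivity at least $4r-3-(d+2n-1)=b+(n+2q)$, which is at least $b$.
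\end{proof}

\begin{corollary}\label{cor:torus}
For $0\leq k<n-d-2$ and any base point,
$$
\pi_k\Mor(\G_m^d\times Q_{2n-1},Q_{2n-1})\cong\bigoplus_{j=0}^d\big(\pi^{\syn}_{k+j,j}\big)^{\oplus\binom{d}{j}}.
$$
The inclusion into continuous maps is given on the $j$th summands by $\tau^j:\pi^{\syn}_{k+j,j}\to\pi_{k+j}S^0$.
\end{corollary}
\begin{proof}
The spectrum $(\G_m^d)_+$ is a wedge containing $\binom dj$ copies of $S^{j,j}$ for each $j$. Apply Theorem \ref{thm:mor} with $q=0$, and Corollary \ref{cor:stems}.
\end{proof}

\begin{remark}
Polynomial loops in a complex semisimple group have the homotopy type of all loops \cite{GR}. Within the range of Corollary \ref{cor:torus}, the analogous statement holds exactly when $d\leq 2$. Indeed, for $d\leq 2$, Theorem \ref{thm:QL} treats $k\geq 1$, and for $k=0$ the class $\eta^j$ generates $\pi_jS^0$ when $j\leq 2$. For $d\geq 3$, the map $\pi^{\syn}_{3,3}=\Z/2\to\pi_3S^0=\Z/24$ shows that some continuous maps are not homotopic to polynomial ones. For $d\geq 4$, the generator of $\pi^{\syn}_{4,4}$ gives a polynomial map which is null-homotopic, but not through polynomial maps.
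\end{remark}

Write $\iota_k:\pi_kM_n(X,q)\to\pi_kM_n^{top}(X,q)$ for the map induced by the inclusion. By Theorem \ref{thm:mor} it is independent of $n$ once $n$ is large relative to $k$, $d$, and $q$. We take $n$ in this range.

\begin{corollary}\label{cor:oka}
Let $X$ be a smooth affine variety of dimension $d\geq 2$.
\begin{enumerate}
\item If $q\leq 1$, then $\iota_k$ is bijective for $k\geq d-1$ and injective for $k=d-2$. If $q\geq d$, it is bijective for all $k\geq 0$.
\item The variety $X$ satisfies the semi-topological Quillen--Lichtenbaum conjecture if and only if, for every $q$, the map $\iota_k$ is bijective for $k\geq d-1$ and injective for $k=d-2$.
\item Let $q\geq 2$. Suslin's conjecture holds for $X$ in weight $q$ if and only if $\iota_k\otimes\Q$ is bijective for $k\geq q$ and injective for $k=q-1$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first two statements follow from Theorems \ref{thm:QL} and \ref{thm:mor}. By Theorem \ref{thm:mor} and (M4), the condition in (3) says that $C(X,\Sigma^{2q,q}\MZ)_{\Q}$ is $(q-1)$-truncated. By Lemma \ref{lem:finite}(2) and (\ref{eqn:rat}), this is equivalent to the integral statement.
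\end{proof}

By Jouanolou's device and homotopy invariance, Suslin's conjecture for smooth affine varieties implies it for all smooth varieties. In view of \cite{Beilinson}, the Oka principle in Corollary \ref{cor:oka}(3), for all $X$ and $q$, would imply the standard conjectures over $\C$.

\begin{thebibliography}{GIKR22}

\bibitem[ABH23]{ABH}
A.~Asok, T.~Bachmann, and M.~J. Hopkins, \emph{On $\mathbb{P}^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.

\bibitem[AHW18]{AHW}
A.~Asok, M.~Hoyois, and M.~Wendt, \emph{Affine representability results in $\mathbb{A}^1$-homotopy theory, II: Principal bundles and homogeneous spaces}, Geom. Topol. \textbf{22} (2018), 1181--1225.

\bibitem[Bei12]{Beilinson}
A.~Beilinson, \emph{Remarks on Grothendieck's standard conjectures}, Regulators, Contemp. Math., vol. 571, Amer. Math. Soc., 2012, pp.~25--32.

\bibitem[Bla16]{Blanc}
A.~Blanc, \emph{Topological $K$-theory of complex noncommutative spaces}, Compos. Math. \textbf{152} (2016), 489--555.

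\bibitem[BHS20]{BHS}
R.~Burklund, J.~Hahn, and A.~Senger, \emph{Galois reconstruction of Artin--Tate $\mathbb{R}$-motivic spectra}, arXiv:2010.10325.

\bibitem[CD19]{CD}
D.-C. Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer Monographs in Mathematics, Springer, 2019.

\bibitem[FH26]{FH}
J.~Fasel and W.~Hornslien, \emph{Exotic Hopf maps, weight shifting and applications to vector bundles}, arXiv:2604.12541.

\bibitem[FHW04]{FHW}
E.~M. Friedlander, C.~Haesemeyer, and M.~E. Walker, \emph{Techniques, computations, and conjectures for semi-topological $K$-theory}, Math. Ann. \textbf{330} (2004), 759--807.

\bibitem[FL92]{FL}
E.~M. Friedlander and H.~B. Lawson, Jr., \emph{A theory of algebraic cocycles}, Ann. of Math. (2) \textbf{136} (1992), 361--428.

\bibitem[FW01]{FW:compK}
E.~M. Friedlander and M.~E. Walker, \emph{Comparing $K$-theories for complex varieties}, Amer. J. Math. \textbf{123} (2001), 779--810.

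\bibitem[FW03]{FW:rat}
E.~M. Friedlander and M.~E. Walker, \emph{Rational isomorphisms between $K$-theories and cohomology theories}, Invent. Math. \textbf{154} (2003), 1--61.

\bibitem[GR75]{GR}
H.~Garland and M.~S. Raghunathan, \emph{A Bruhat decomposition for the loop space of a compact group: a new approach to results of Bott}, Proc. Nat. Acad. Sci. U.S.A. \textbf{72} (1975), 4716--4717.

\bibitem[GIKR22]{GIKR}
B.~Gheorghe, D.~C. Isaksen, A.~Krause, and N.~Ricka, \emph{$\mathbb{C}$-motivic modular forms}, J. Eur. Math. Soc. \textbf{24} (2022), 3597--3628.

\bibitem[HP23]{HP}
P.~J. Haine and P.~Pstr\k{a}gowski, \emph{Spectral weight filtrations}, arXiv:2309.15072.

\bibitem[Hel13]{Heller}
J.~Heller, \emph{Motivic strict ring spectra representing semi-topological cohomology theories}, arXiv preprint, April 2013. Numbering refers to this version.

\bibitem[Hoy15]{Hoyois}
M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015), 173--226.

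\bibitem[KP15]{KP}
A.~Krishna and J.~Park, \emph{Semitopologization in motivic homotopy theory and applications}, Algebr. Geom. Topol. \textbf{15} (2015), 823--861.

\bibitem[Lev08]{Levine:coniveau}
M.~Levine, \emph{The homotopy coniveau tower}, J. Topol. \textbf{1} (2008), 217--267.

\bibitem[Lev14]{Levine:comp}
M.~Levine, \emph{A comparison of motivic and classical stable homotopy theories}, J. Topol. \textbf{7} (2014), 327--362.

\bibitem[Lev15]{Levine:AN}
M.~Levine, \emph{The Adams--Novikov spectral sequence and Voevodsky's slice tower}, Geom. Topol. \textbf{19} (2015), 2691--2740.

\bibitem[MNN17]{MNN}
A.~Mathew, N.~Naumann, and J.~Noel, \emph{Nilpotence and descent in equivariant stable homotopy theory}, Adv. Math. \textbf{305} (2017), 994--1084.

\bibitem[Mor12]{Morel}
F.~Morel, \emph{$\mathbb{A}^1$-algebraic topology over a field}, Lecture Notes in Math., vol. 2052, Springer, 2012.

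\bibitem[Pst23]{Pst}
P.~Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. \textbf{232} (2023), 553--681.

\bibitem[Rio05]{Riou}
J.~Riou, \emph{Dualit\'e de Spanier--Whitehead en g\'eom\'etrie alg\'ebrique}, C. R. Math. Acad. Sci. Paris \textbf{340} (2005), 431--436.

\bibitem[Spi10]{Spitzweck}
M.~Spitzweck, \emph{Relations between slices and quotients of the algebraic cobordism spectrum}, Homology Homotopy Appl. \textbf{12} (2010), no.~2, 335--351.

\bibitem[Voe10]{V:cdh}
V.~Voevodsky, \emph{Unstable motivic homotopy categories in Nisnevich and cdh-topologies}, J. Pure Appl. Algebra \textbf{214} (2010), 1399--1406.

\bibitem[Voe11]{V:BK}
V.~Voevodsky, \emph{On motivic cohomology with $\mathbf{Z}/l$-coefficients}, Ann. of Math. (2) \textbf{174} (2011), 401--438.

\bibitem[Wei26]{Wei}
C.~Wei, \emph{Algebraic and semi-topological Quillen--Lichtenbaum comparisons for singular schemes}, arXiv:2604.27373.

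\end{thebibliography}
\end{document}
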